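\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\de{\delta}
\def\k{\kappa}
\def\la{\lambda}
\def\th{\theta}
\def\La{\Lambda}
\def\bE{\mathbf{E}}
\def\C{\mathcal{C}}
\def\av#1{\langle #1\rangle}
\def\v2{\vskip2mm}
\def\n{\noindent}
\def\pf{\n{\it Proof.}\ }

\begin{document}

\begin{center}
{\bf The percolation transition of the sites rarely visited\\ by a two-dimensional random walk}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip6mm
\n{\it running head}: percolation of rarely visited sites

\v2
\n{\it key words}: two-dimensional random walk; local time; vacant set; giant cluster; killed random walk; harmonic measure

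\vskip6mm

\begin{abstract}
Let a simple random walk make $\th N^2\log N$ steps on the two-dimensional torus of side $N$. We prove that the sites visited at most $\la\log N$ times contain a giant cluster if and only if $\th<\la+1/\pi$, and that the remaining sites contain one if and only if $\th>\la+1/\pi$. The giant cluster is unique. Its density converges to the probability that a Feller diffusion stays on one side of a straight line. In particular the rarely visited sites cease to percolate when the proportion of unvisited sites falls below $e^{-1/2}$. The proof shows that, given the local times on a set $A$, the mean square root of the local time is, up to an explicit drift, almost harmonic for the walk killed on $A$.
\end{abstract}

\section{Introduction and main results}

Consider a simple random walk on the torus $(\Z/N\Z)^2$, started at any site and run for $n=\lfloor\th N^2\log N\rfloor$ steps, where $\th>0$. Let $\nu(x)$ be the number of its visits to $x$. On this time scale the walk covers a non-degenerate part of the torus: the expected proportion of unvisited sites tends to $e^{-\pi\th/2}$ \cite{C}. We ask when the sites that the walk neglects are connected over long distances.

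The local picture of the unvisited sites is governed by the walk killed on a fixed finite set $A$, and is well understood. Refining a ratio theorem of Kesten \cite{K}, Uchiyama \cite{U} obtained the asymptotic form of the killed transition probability throughout the parabolic region. For the simple walk it is $\pi^2u_A(x)u_A(y)(\log n)^{-2}p^n(y-x)$, where $u_A$ is the harmonic function of the killed walk. Comets, Popov and Vachkovskaia \cite{CPV} described the unvisited sites near a given late point. Such results do not decide global connectivity, for which $A$ has to be large, random and dependent on the path.

In dimensions $d\ge3$ the connectivity question was raised by Benjamini and Sznitman \cite{BS} and led to the random interlacements \cite{Sz}. The unvisited sites undergo a phase transition there \cite{TW,DGRST}, at a point for which no formula is known. In two dimensions the path itself cuts the unvisited set into pieces, and simulations show no sharp threshold \cite{KK,FK}. The closest rigorous result I know is that of Gao, Nolin and Qian \cite{GNQ}. For a box with wired boundary and times of order $N^2\log^2N$, they show that the box is not crossed by sites where the square root of the local time exceeds that of its mean by $C\sqrt{\log\log N}$. They use the isomorphism with the Gaussian free field \cite{EKMRS}. At times of order $N^2\log N$ the free field term in that identity is as large as the local time itself.

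We show that a sharp transition does exist in the plane once the unvisited sites are joined by the least visited ones, and that both the critical point and the order parameter can be computed. For $\la>0$ put
$$V_-=\{x:\nu(x)\le\la\log N\},\qquad V_+=\{x:\nu(x)>\la\log N\}.$$
Paths and clusters are nearest-neighbour ones, and the prefix $*$ means that diagonal steps are allowed. Let $Z$ be the Feller diffusion, absorbed at zero,
$$dZ_u=2\sqrt{Z_u/\pi}\,dB_u,\qquad Z_0=\th,$$
and put
$$\phi(u)=\la+\frac{1-u}{\pi},\qquad
\rho_\pm=P\big[\pm(Z_u-\phi(u))>0\ \mbox{ for all }0\le u\le1\big].$$
Note that $\rho_\pm>0$ if and only if $\pm(\th-\la-1/\pi)>0$.

\begin{thm}\label{thm1}
Let $\th,\la>0$. For either sign, as $N\to\infty$,
$$N^{-2}\,\sharp\{\mbox{largest cluster of }V_\pm\}\ \longrightarrow\ \rho_\pm\qquad\mbox{in probability,}$$
and the second largest cluster of $V_\pm$ has $o(N^2)$ sites in probability. If $\rho_\pm>0$, then with probability tending to one every $*$-cluster of $V_\mp$ has diameter at most $N/\log N$.
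\end{thm}

\n{\sc Remark 1.} (a) The mean number of visits to a site is $\th\log N$. Thus the critical level lies below the mean by $\pi^{-1}\log N$, which is half the Green function of a disc of radius $N$ at its centre.

(b) The variable $Z_u\log N$ describes the average local time within distance $N^{1-u}$ of a typical site. The process $\sqrt Z$ is a Brownian motion with drift $-1/(2\pi\sqrt Z)$. The line $\phi$ is what one gets by deleting the noise and requiring the final value $\la$. Most of the work goes into justifying this deletion.

(c) We do not determine the width of the critical window, nor whether a bounded number of visits would suffice in the first half of the next corollary.

\v2
For $\th<1/\pi$ the diffusion is, with positive probability, absorbed before it meets the line $(1-u)/\pi$. Hence we have the following

\begin{cor}\label{cor1}
If $\th<1/\pi$, there is $c(\th)>0$ such that, for every $\la>0$, with probability tending to one $V_-$ has a cluster of at least $c(\th)N^2$ sites. If $\th>1/\pi$, then for all small $\la>0$, with probability tending to one every cluster of $V_-$ has diameter at most $N/\log N$. At the critical time $\pi^{-1}N^2\log N$ the expected proportion of unvisited sites tends to $e^{-1/2}$.
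\end{cor}

The theorem is deduced from a crossing estimate for the walk on $\Z^2$. From now on the walk $S$ runs in continuous time with jump rate one, and $L(y)$ is the time it spends at $y$. Put
$$K=\log N,\qquad q=K^{20},\qquad v=\la K,\qquad U(x,r)=\{y:|y-x|<r\}.$$
An {\it $(x,R)$-passage} is a stretch of the path from an entrance into $U(x,q^2R)$ to the next exit from $U(x,q^3R)$. Given $(x,R)$, let $P^T$ be the law of the walk started anywhere outside $U(x,q^2R)$ and stopped at the end of its $T$-th passage. Write
$$t=\frac2\pi\,T\log q,$$
which is essentially the mean local time near $x$.

Fix an integer $b\ge1$. Let $W^+$ (resp. $W^-$) be the set of sites within $\ell^\infty$-distance $b$ of a site where $L\ge v$ (resp. $L\le v$), and let $W^0=W^+\cap W^-$. For $\circ\in\{+,0\}$, let $\C^\circ(x,R)$ be the event that a $*$-path in $W^\circ\setminus U(x,R)$ joins $U(x,R+2)$ to the complement of $U(x,qR)$.

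\begin{prop}\label{prop1}
Fix $\la,\de>0$ and $b$. For all large $N$, all $q\le R\le N$ and all $T\le K^3$:

{\rm(i)} if $t\le v+\pi^{-1}\log R-\de K$, then $P^T[\C^+(x,R)]\le e^{-K^{0.9}}$;

{\rm(ii)} if $t\ge v+\pi^{-1}\log R+\de K$, then $P^T[\C^0(x,R)]\le e^{-K^{0.9}}$.
\end{prop}

To prove it we reveal $L$ on a set $A$ that contains the crossing cluster, and send an independent walk from $x$ until it is killed on $A$. For the free field, the conditional mean of the field would be a martingale along this walk. Arguments of that kind are familiar from \cite{LW,DL,DW,AGS}. The local time has no such Markov property. In its place we use the fact that the pieces of the path between suitable regeneration times can be permuted and reversed without changing $L$ on $A$. An elementary computation with random pairings then shows that $\sqrt L$, suitably smoothed, is almost a martingale apart from the drift in Remark 1(b). The regeneration is an instance of Nummelin's splitting \cite{N}, and rewiring of this kind is known for loop soups \cite{W}.

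Proposition \ref{prop1} is proved in Section 2 and Theorem \ref{thm1} in Section 3. The letters $c,C$ denote positive constants, and $N$ is always taken large in terms of all fixed parameters.

\section{The square root of the local time and proof of Proposition \ref{prop1}}

\subsection{Preliminary results}

We use the following standard facts \cite{L,LL}. For a finite set $D$ let $\tau_D$ be the first time outside $D$, let $G_D$ be the Green function, and put $H_D(y,\xi)=P_y[S_{\tau_D}=\xi]$. The potential kernel satisfies $a(y)=\frac2\pi\log|y|+\mbox{const}+O(|y|^{-2})$, and
\begin{equation}\label{green}
G_D(y,y')=E_y[a(S_{\tau_D}-y')]-a(y-y').
\end{equation}
If $D=U(o,r)$ and $y,y'\in U(o,r/2)$, then
\begin{equation}\label{harn}
H_D(y,\xi)\asymp H_D(o,\xi),\qquad |H_D(y,\xi)-H_D(y',\xi)|\le C\frac{|y-y'|}{r}H_D(o,\xi).
\end{equation}
Let $A$ be connected and infinite, and put $d(y)={\rm dist}(y,A)$. The Beurling estimate \cite{K2} states that
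\begin{equation}\label{beur}
P_y[S\mbox{ leaves }U(y,Md(y))\mbox{ before it hits }A]\le CM^{-1/2}\qquad(y\notin A).
\end{equation}

We also use Bernstein's inequality. If $X_i\ge0$ are adapted and $E_{i-1}X_i^k\le k!\,\sigma^k$ for all $k$, then
\begin{equation}\label{bern}
P\Big[\Big|\sum_{i\le T}(X_i-E_{i-1}X_i)\Big|>u\Big]\le2\exp\Big\{-c\Big(\frac{u^2}{T\sigma^2}\wedge\frac u\sigma\Big)\Big\}.
\end{equation}
By the Markov property (Kac's moment formula), the hypothesis holds for an occupation time whose mean is at most $\sigma$ from every starting point. For a counting functional it holds with $C(\sigma+1)$ in place of $\sigma$.

\begin{lem}\label{lem-g}
Let $A$ be connected with finite complement, and put $g_A(y)=G_{A^c}(y,y)$. Then $g_A$ is superharmonic on $A^c$, and $g_A(y)=\frac2\pi\log d(y)+O(1)$ there, uniformly in $A$.
\end{lem}

\pf Put $\omega_y=H_{A^c}(y,\cdot)$. By (\ref{green}), $g_A(y)=\sum_\xi\omega_y(\xi)a(\xi-y)$, so the estimate follows from (\ref{beur}). Applying (\ref{green}) again with $y'=\xi\in A$ gives
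$$g_A(y)=\sum_{\xi,\xi'}\omega_y(\xi)\omega_y(\xi')a(\xi-\xi').$$
Since $a$ is a positive mixture of functions $1-\cos(\alpha\cdot y)$, this form is concave on probability vectors. Finally, $y\mapsto\omega_y$ is harmonic on $A^c$. \qed

\v2
The {\it core} of an $(x,R)$-passage is its part from the first to the last visit to $B=U(x,2qR)$; it may be empty. The next lemma is a form of the decoupling used in \cite{DPRZ}.

\begin{lem}\label{lem-dec}
Let $R\ge q$ and $T\le K^5$. Take $T$ independent passages with arbitrarily prescribed first and last points. The joint law of their cores is at most $C$ times that under $P^T$.
\end{lem}

\pf Let $\sigma$ be the hitting time of $B$, let $\tau$ be the exit time of $U(x,q^3R)$, and let $H$ be the corresponding exit distribution. Let $z$ be at distance $q^2R+O(1)$ from $x$. Then $P_z[\sigma<\tau]=p+O(1/q)$, where $p$ is close to $1/2$ and does not depend on $z$.

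From any site at distance $q^2R-1$ or more from $x$, the hitting distribution of $B$ is $u_B(\cdot)(1+O(q^{-1}\log q))$, where $u_B$ is the hitting distribution from infinity \cite[Theorem 2.1.3]{L}. Subtracting the paths with $\tau<\sigma$, and arguing in the same way with (\ref{harn}), we get
$$P_z[\sigma<\tau,S_\sigma=e]=p\,u_B(e)(1+O(q^{-1/2})),$$
$$P_z[\tau<\sigma,S_\tau=\xi]=(1-p)H(x,\xi)(1+O(q^{-1/2})).$$
The first relation controls the part of a passage before its core. The second controls an empty core, and also the part after the core, on stopping that part at radius $q^2R$. Since $H(z,\xi)=H(x,\xi)(1+O(1/q))$, the conditional law of a core is within a factor $1+O(q^{-1/2})$ of a fixed law. As $Tq^{-1/2}\to0$, both laws in the lemma are within a bounded factor of the same product law. \qed

\v2
Fix $\eta>0$. The $i$-th {\it ring} of a site $y$ is $\{y':3bi\le|y'-y|_\infty\le3bi+2b\}$, $i\ge1$. Call it {\it flat} if the oscillation of $\sqrt L$ on it is at most $\eta\sqrt K$.

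\begin{lem}\label{lem-ring}
There is $i_0=i_0(\eta,b)$ such that, for $q\le R\le N$ and $T\le K^3$, the following holds with $P^T$-probability at least $1-e^{-K}$. We have $L\le K^5$ on $U(x,2qR)$, and every $y\in U(x,qR)$ has a flat ring of index at most $i_0$.
\end{lem}

\pf The first claim follows from (\ref{bern}) with $\sigma=CK$. For the second we use the exponential martingale of Donsker and Varadhan.

Let $B$ be the square made of the first $i_0$ rings of $y$ and their interior. The walk watched only in $B$ is a chain $X$ with symmetric rates. These are at least $1/4$ on lattice edges and have total at most one at each site. Let $\mathcal L$ be its generator and $\mathcal E$ its Dirichlet form. For $\varphi:B\to[1,K^3]\cap\Z$ the process
$$\varphi(X_s)\exp\Big\{-\int_0^s(\mathcal L\varphi/\varphi)(X_u)\,du\Big\}$$
is a martingale. Hence $P^T[\mathcal E(\varphi,L/\varphi)\ge10K]\le K^3e^{-10K}$.

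There are at most $K^{3\sharp B}$ such functions, so we may take a union bound over $\varphi$ and $y$, and then choose $\varphi=\lfloor\sqrt L\rfloor+1$. Both $\varphi$ and $L/\varphi$ are within $1$ of $\sqrt L$. Thus
$$10K\ge\tfrac12\mathcal E(\sqrt L,\sqrt L)-C\sharp B,$$
and $\mathcal E(\sqrt L,\sqrt L)\le21K$. If the $i$-th ring is not flat, then by the Schwarz inequality along a path in it, it contributes at least $c\eta^2K/(bi)$ to this energy. The rings are disjoint and $\sum1/i=\infty$, so a large $i_0$ will do. \qed

\subsection{Marked strands}

A {\it cell} $D$ with centre $o$ and inner part $D'$ is one of the following:
\begin{itemize}
\item a site $D=\{o\}$, with $D'$ consisting of $o$ and its four neighbours;
\item a disc $D=U(o,r)$ with $r=2^k\ge64$ and $o\in(r/8)\Z^2$, with $D'=U(o,r/2)$.
\end{itemize}
We work under $P^T$, with $D\subset U(x,2qR)$, and write $H=H_D$. A {\it strand} is a stretch of the path that steps into $D$ from a site $\xi\notin D$ and ends at its first site $\xi'\notin D$. Let $J(\xi,\xi')$ be the probability that the walk at $\xi$ next performs such a strand. This kernel is symmetric.

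There is an absolute constant $\k_0$ such that
\begin{equation}\label{3G}
H(o,\xi)H(o,\xi')\le\k_0J(\xi,\xi').
\end{equation}
For a site this is obvious. For a disc, let $p$ be the probability that the walk from $\xi$ steps into $D$ and reaches $D'$ before leaving $D$. Reversibility and (\ref{green}) give $H(o,\xi)\le Cp$, and (\ref{harn}) gives $J(\xi,\xi')\ge cpH(o,\xi')$.

{\it Mark} each strand independently with probability $H(o,\xi)H(o,\xi')/\k_0J(\xi,\xi')$. Different cells use independent coins. Let $(\xi_k,\xi_k')$, $k=1,\ldots,m$, be the ends of the marked strands in their order of appearance, and put
$$\ell_D=\k_0m.$$
A marked strand ends with law $H(o,\cdot)$, wherever it starts. Hence, for the unstopped walk, the {\it pieces} of path between consecutive marked strands are i.i.d. The unmarked transitions have symmetric weights, so the law of a piece is invariant under time reversal.

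For $y\in D'$ put $\zeta_y(\xi)=H(y,\xi)/H(o,\xi)$. This is bounded by an absolute constant, and is harmonic in $y$ at the sites of $D\cap D'$. For a function $z$ on the boundary of $D$ write, with $\xi_{m+1}=\xi_1$,
$$\av{z}=\frac1{2m}\sum_{k=1}^m\big(z(\xi_k)+z(\xi'_k)\big),\qquad
\av{zz}=\frac1m\sum_{k=1}^mz(\xi'_k)z(\xi_{k+1}).$$
Both are $0$ if $m=0$. For a disc, the function $h(y)=a(y-o)+G_D(y,o)$ is harmonic in $D$. Put
$$\chi(y)=1+\k_0^{-1}\big[2h(y)-G_D(y,y)-G_D(o,o)\big].$$
Call the disc {\it regular} if $|\av{\zeta_y}-1|\le\eta$ and $|\av{\zeta_y\zeta_y}-\chi(y)|\le\eta$ for all $y\in D'$. For a square $Q$ let $\bar L_Q$ be the average of $L$ over $Q$.

\begin{lem}\label{lem-lln}
Fix $\e>0$ and let $R\ge q$. Let $D$ be a disc cell and $Q$ a square, both in $U(x,2qR)$, with radius and side at least $R/q^{10}$. For every $T$, each of the events
$$|\ell_D-t|>\e(t\vee K),\qquad|\bar L_Q-t|>\e(t\vee K),\qquad\{\ell_D\ge\e K,\ D\mbox{ is not regular}\}$$
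has $P^T$-probability at most $e^{-K^{0.95}}$. Also $E^T\ell_D^2\le C(t\vee K)^2$.
\end{lem}

\pf A strand from $\xi$ to $\xi'$ spends a mean time $H(o,\xi)H(o,\xi')/J(\xi,\xi')$ at $o$. So by (\ref{green}) a passage contributes on average $\frac2\pi\log q+O(1/q)$ to $\ell_D$, and likewise to $\bar L_Q$. From any site, the mean of what it still contributes is at most $C\log q$. Thus (\ref{bern}) gives the first two bounds and the moment bound.

The two ends $(\xi_1',\xi_2)$ of a piece each have law $H(o,\cdot)$, so $\zeta_y$ has mean one at either end. We claim that
\begin{equation}\label{chi}
E[\zeta_y(\xi_1')\zeta_y(\xi_2)]=\chi(y).
\end{equation}
Let $G$ be the Green function of $U(o,\varrho)$ for a large $\varrho$, and put
$$I(y,y')=\sum_{\xi,\xi'}H(y,\xi)G(\xi,\xi')H(y',\xi')=G(y,y')-G_D(y,y').$$
Define $I_0$ by the same sum for the walk that is also killed at its first mark. The left side of (\ref{chi}) is the limit of $I_0(y,y)/\k_0$ as $\varrho\to\infty$. Decomposing at the first mark gives $I(y,y')=I_0(y,y')+I_0(y,o)I(o,y')/\k_0$, whence
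$$I_0(y,y)=I(y,y)-\frac{I(y,o)^2}{\k_0+I(o,o)}.$$
Now $I(y,y')=G(o,o)-a(y-y')-G_D(y,y')+o(1)$ and $G(o,o)\to\infty$. This gives (\ref{chi}).

By (\ref{harn}) and (\ref{chi}), $\zeta_y$ and $\chi$ are $C/r$-Lipschitz in $y$. So regularity need only be checked, with $\eta/2$, at a bounded number of sites. Hoeffding's inequality for the i.i.d. pieces, summed over $m\ge\e K/\k_0$, completes the proof; the single pair $(\xi_m',\xi_1)$ changes the averages by $O(1/m)$. \qed

\subsection{Almost harmonicity}

Consider $m$ dominoes. Each of their $2m$ ends is {\it kept}, independently, with a given probability $z\in[0,1]$ depending on the end. Let $\av z$ and $\av{z^2}$ be averages over the ends, and let $\av{zz}$ be the average over the dominoes of the product of their two values. Arrange the dominoes in a single ring, with uniformly random order and orientations. Let $M$ be the number of junctions at which both ends are kept. Put $f(j)=\Gamma(j+\frac12)/\Gamma(j)$, with $f(0)=0$.

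\begin{lem}\label{lem-dom}
We have $|Ef(M)-\sqrt m\av z|\le C$. If $\av z$ is bounded away from zero, then
\begin{equation}\label{dom}
Ef(M)=\sqrt m\av z+\frac{3\av z^2-2\av{zz}-2}{8\sqrt m\av z}+O(1/m).
\end{equation}
\end{lem}

\pf We may suppose $m\ge3$. Two ends of different dominoes are joined with probability $1/(2m-2)$. Hence $\mu=EM$ satisfies
$$\mu=\frac{2m^2\av z^2-m\av{z^2}-m\av{zz}}{2m-2}=m\av z^2+\av z^2-\tfrac12\av{z^2}-\tfrac12\av{zz}+O(1/m).$$
Two such junctions with four distinct ends occur together with probability $1/(2m-2)(2m-4)$, unless both join the same two dominoes, which is impossible. It follows that $EM(M-1)\le\mu^2(m-1)/(m-2)$, so ${\rm Var}\,M\le C\mu$ and $E|\sqrt M-\sqrt\mu|\le C$. As $|f(j)-\sqrt j|\le1$, the first assertion follows.

More precisely, the ordered pairs of possible junctions that share an end have total weight $8m^3\av{z^2}\av z^2+O(m^2)$. Those that join the same two dominoes have weight $O(m^2)$. Subtracting both gives
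$${\rm Var}\,M=m\av z^2\big(1+\av z^2-2\av{z^2}\big)+O(1).$$
Exchanging two dominoes, reversing one, or changing one coin alters $M$ by at most $4$. So the Azuma--Hoeffding inequality gives $E|M-\mu|^3=O(m^{3/2})$. Since $f(j)=\sqrt j-1/(8\sqrt j)+O(j^{-3/2})$, Taylor's formula yields
$$Ef(M)=\sqrt\mu-\frac1{8\sqrt\mu}-\frac{{\rm Var}\,M}{8\mu^{3/2}}+O(1/m).$$
On substituting, the terms in $\av{z^2}$ cancel and (\ref{dom}) remains. \qed

\v2
We now smooth the local time. Fix an absolute constant $\k_1\ge\k_0\sup\zeta^2$, large enough for (\ref{range}) below. Let $y\in D'$ and $\k\in[\k_1,2\k_1]$, and put
$$\gamma=G_D(y,y)-\k.$$
Keep each end $\xi$ of each marked strand with probability $z(\xi)=\sqrt{\k_0/\k}\,\zeta_y(\xi)$. Let $M$ be the number of marked strands with both ends kept. Let $\La$ be a sum of $M$ independent exponential variables of mean $\k$. For an event $F$ of positive probability determined by the values of $L$ outside $D$, put
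$$\Phi_F(y,\gamma)=E^T[\sqrt\La\,|\,F].$$

\begin{lem}\label{lem-key}
{\rm(a)} $\Phi_F(y,\gamma)$ is the same for all cells to which the definition applies. If $y\notin D$, then $\Phi_F(y,\gamma)=E^T[\sqrt{L(y)}\,|\,F]+O(1)$.

{\rm(b)} $\Phi_F(y,\gamma)=E^T[\sqrt{\ell_D}\av{\zeta_y}+\Theta\,|\,F]$, where $|\Theta|\le C$. If $D$ is a regular disc and $\eta\le1/2$, then
\begin{equation}\label{theta}
\Theta=\frac{\gamma+\frac12\k_0+G_D(o,o)-2h(y)+O(\eta)}{4\sqrt{\ell_D}}+O(1/\ell_D).
\end{equation}
All constants are absolute.
\end{lem}

\pf (a) We show that for small $s>0$
\begin{equation}\label{lap}
E^T[e^{-s\La}\,|\,F]=E^T[e^{-s'L(y)}\,|\,F],\qquad 1/s'=1/s-\gamma.
\end{equation}
This determines the conditional law of $\La$ without reference to $D$.

First let $y\in D$. Condition on the path outside $D$, including the ends of all strands. For the $i$-th strand put $e_i=H(y,\xi)H(y,\xi')/J(\xi,\xi')$. It is counted in $M$ with probability $e_i/\k$. It visits $y$ with probability $e_i/G_D(y,y)$, and then spends there an exponential time of mean $G_D(y,y)$. So the two conditional Laplace transforms are
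$$\prod_i\Big(1-\frac{e_i}{1/s+\k}\Big)\qquad\mbox{and}\qquad\prod_i\Big(1-\frac{e_i}{1/s'+G_D(y,y)}\Big),$$
and they agree.

If $y\notin D$, then $D=\{o\}$ and $\gamma=-\k$. The strands $y\to o\to y$ occur at rate $1/16$ in the local time at $y$, independently of the walk watched outside $D$. Each is counted with probability $16/\k$. Thus, given $L$ outside $D$, $M$ is Poisson with mean $L(y)/\k$, and (\ref{lap}) holds again. In this case $\La$ has conditional mean $L(y)$ and variance $2\k L(y)$, which gives the second assertion.

(b) Permute the $m-1$ complete pieces, and reverse any of them. This leaves $L$ outside $D$ unchanged. A piece begins and ends in $U(x,q^2R)$, so the number of passages that end during it is not changed by reversal. Hence the operation is compatible with the stopping rule, and for each value of $m$ it preserves the law of the marked path outside $D$.

We may therefore apply a uniformly random such operation before the ends are kept. This puts us in the situation of Lemma \ref{lem-dom}, with dominoes $(\xi'_k,\xi_{k+1})$, $k=1,\ldots,m$. Since $E[\sqrt\La\,|\,M]=\sqrt\k f(M)$, the bound on $\Theta$ follows. On a regular disc (\ref{dom}) gives
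$$\Theta=\frac{3\k_0\av{\zeta_y}^2-2\k_0\av{\zeta_y\zeta_y}-2\k}{8\sqrt{\ell_D}\,\av{\zeta_y}}+O(1/\ell_D).$$
Replacing $\av{\zeta_y}$ by $1$, $\av{\zeta_y\zeta_y}$ by $\chi(y)$, and $\k$ by $G_D(y,y)-\gamma$, we obtain (\ref{theta}). \qed

\v2
The point of (b) is that every term is harmonic in $y$ except $\gamma/4\sqrt{\ell_D}$ and the errors, whatever the event $F$ may be.

\subsection{Proof of Proposition \ref{prop1}}

We take $x=0$ to simplify the notation, and suppose $\de\le1\wedge(\la/4)$. The number $\eta$ will be chosen small in terms of $\la$ and $\de$. The constants $c,C$ may depend on $\la$, but not on $\de$ or $\eta$.

We prove (i) by induction on $R$, assuming it for all centres and all radii in $[q,R/q^4]$. For $R<q^5$ nothing is assumed. We then prove (ii), using (i) with $\eta$ in place of $\de$. The two proofs run together. In case (i) put $W=W^+$ and $\de'=\de$; in case (ii) put $W=W^0$ and $\de'=\eta$. Call a cell {\it good} if it is a regular disc, of radius $r$ say, and
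$$\ell_D\ge v+\pi^{-1}\log r-2\de'K.$$
In particular $\ell_D\ge v/2$ for a good cell.

\v2\n{\it Step 1: the killing set.}
Let $\mathcal X$ be the set of sites of $U(0,qR)$ that are joined to its complement by a $*$-path in $W\setminus U(0,R)$. Suppose each $y\in\mathcal X$ has a flat ring of index at most $i_0$, and let $Q_y$ be the square made of the first such ring and its interior. Put
$$\mathcal A=U(0,qR/2)^c\cup\bigcup_{y\in\mathcal X}Q_y.$$
Let $F_A$ be the event that the crossing occurs, these rings exist, $\mathcal A=A$, and $L\le K^5$ on $A\cap U(0,qR)$. The set $\mathcal X$ and the rings can be found by exploring inward from the outside, and only sites of $\mathcal A$ are inspected. So $F_A$ is determined by the values of $L$ on $A$. The events $F_A$ are disjoint. By Lemma \ref{lem-ring} it suffices to bound the probability of their union $F_*$.

Fix $A$ with $P^T[F_A]>0$. It is connected, has finite complement, and satisfies $R/2\le d(0)\le R+2$.

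Let $x\in A\cap U(0,qR/4)$ have a neighbour outside $A$. Then $x$ lies on the flat ring of some $y\in\mathcal X$. The $*$-path from $y$ to the outside passes through the middle line of this ring. So the ring contains a site with $L\ge v$, and in case (ii) also a site with $L\le v$. Thus, on $F_A$,
\begin{equation}\label{bdry}
\sqrt{L(x)}\ge\sqrt v-\eta\sqrt K\ \mbox{ in case (i)},\qquad
\sqrt{L(x)}\le\sqrt v+\eta\sqrt K\ \mbox{ in case (ii)}.
\end{equation}
The same path shows that, in both cases,
\begin{equation}\label{arms}
\C^+(x,R')\mbox{ occurs for all }q\le R'\le R/q^4.
\end{equation}

\v2\n{\it Step 2: there are few bad scales.}
Let $x\in U(0,qR)$ and $R'=2^k\in[q,R/q^4]$, and let $T'$ be the number of $(x,R')$-passages. Call $R'$ {\it bad for $x$} if $T'\le K^5$, the event $\C^+(x,R')$ occurs, and some disc cell contained in $U(x,qR')\setminus U(x,R')$, with radius in $[R'/q,R']$, is not good. There are at most $q^5$ such cells.

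Condition on the path outside the $(x,R')$-passages, their end points included, and on the marks of the cells disjoint from $U(x,q^3R')$. This determines $T'$, and also which radii $R''\ge q^4R'$ are bad for $x$. Let $t'=\frac2\pi T'\log q$ and apply Lemma \ref{lem-dec}.

If $t'\le v+\pi^{-1}\log R'-\de'K$, then $\C^+(x,R')$ is unlikely by (i) at radius $R'$. Otherwise, by Lemma \ref{lem-lln}, it is unlikely that one of the cells fails to be good. In either case the conditional probability that $R'$ is bad is at most
$$Ce^{-K^{0.9}}+Cq^5e^{-K^{0.95}}\le e^{-K^{0.85}}.$$

So the probability that $j=\lceil K^{0.2}\rceil$ radii, with successive ratios at least $q^4$, are all bad for $x$ is at most $(2K)^je^{-K^{1.05}}$, after summing over the choice of radii. Also $P^T[T'>K^5]\le e^{-K^2}$ by (\ref{bern}) with $\sigma=CK$. Summing over $x$, we obtain an event $\Omega$ with $P^T[\Omega^c]\le e^{-K}$, on which all the numbers $T'$ are at most $K^5$ and each $x$ has at most $CK^{0.2}\log q$ bad radii.

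\v2\n{\it Step 3: a walk killed on $A$.}
Attach to each $y\notin A$ a cell $D(y)\subset A^c$ and a random successor $y'\in D(y)'$ as follows.
\begin{itemize}
\item If $d(y)<256$, take $D(y)=\{y\}$, and let $y'$ be a uniform neighbour of $y$.
\item Otherwise take the disc cell of radius $r\in(d(y)/8,d(y)/4]$ whose centre is nearest to $y$, and let $y'$ have the exit distribution of $U(y,r/4)$ from $y$.
\end{itemize}
Iterating from $y_0=0$ gives a chain $y_0,y_1,\ldots$, which stops when it reaches $A$, at a site $x$. It is a subsequence of a simple random walk killed on $A$, taken independent of $S$. We write $\bE$ for expectation over this chain.

Let $n_k$ be the number of $j$ with $2^k\le d(y_j)<2^{k+1}$. From such a site, with probability at least $c$, the chain is absorbed or reduces $d$ by a prescribed large factor within $C$ steps. In the latter case, by (\ref{beur}), with probability at least $1/2$ it never returns to this range. So the $n_k$ have uniformly geometric tails. Hence the total number of steps has second moment $O(K^2)$, and $\bE\max_kn_k\le C\log K$.

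Let $p(y)=P^T[D(y)\mbox{ is not good}\,|\,F_A]$. We claim that
\begin{equation}\label{sump}
\sum_AP^T[F_A]\;\bE\sum_jp(y_j)\le K^{0.3}P^T[F_*]+CKe^{-K}.
\end{equation}
By (\ref{beur}), outside an event of probability $CKq^{-1/4}$ for the chain, we have $|y_j-x|\le\sqrt q\,d(y_j)$ for all $j$, and in particular $|x|<qR/4$. By the Schwarz inequality the exceptional event contributes $O(1)$ to the expected number of steps.

Off that event, consider a step with $q^2\le d(y_j)\le R/q^5$. Choose $R'=2^k$ with $|y_j-x|/4<R'\le|y_j-x|/2$. Then $D(y_j)$ is one of the cells attached to $(x,R')$ in Step 2. If it is not good, then on $F_A\cap\Omega$ the radius $R'$ is bad for $x$, by (\ref{arms}). Each $R'$ corresponds to $O(\log q)$ dyadic ranges of $d$. The steps not yet considered also occupy $O(\log q)$ such ranges.

So on $F_A\cap\Omega$ the expected number of steps whose cell is not good is at most $CK^{0.2}(\log K)^3$. On $\Omega^c$ it is at most $CK$. This proves (\ref{sump}).

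\v2\n{\it Step 4: the martingale.}
Put
$$\gamma(y)=g_A(y)-2\k_1,\qquad Y(y)=\Phi_{F_A}(y,\gamma(y)),\qquad w(y)=\sqrt{v+\tfrac12g_A(y)}.$$
By Lemma \ref{lem-g}, for $z\in D(y)'$,
\begin{equation}\label{range}
0\le g_A(z)-G_{D(y)}(z,z)\le C\le\k_1.
\end{equation}
So, by Lemma \ref{lem-key}(a), $Y(y)$ and $Y(y')$ are well defined and may both be computed with the cell $D=D(y)$. Lemma \ref{lem-g} also shows that $\Delta(y)=g_A(y)-\bE g_A(y')$ lies in $[0,C]$.

Harmonic functions have the mean value property for the step $y\to y'$. Lemma \ref{lem-key}(b) therefore gives
$$\bE Y(y')-Y(y)=-\frac{\Delta(y)}4E^T[\ell_D^{-1/2};\,D\mbox{ good}\,|\,F_A]+O(\epsilon(y)),$$
where $\epsilon(y)=\eta K^{-1/2}+p(y)$. By Taylor's formula, $\bE w(y')-w(y)=-\Delta(y)/4w(y)+O(K^{-3/2})$. Hence $\Xi=Y-w$ satisfies
\begin{equation}\label{step}
\bE\,\Xi(y')-\Xi(y)=\frac{\Delta(y)}4\Big(\frac1{w(y)}-E^T[\ell_D^{-1/2};\,D\mbox{ good}\,|\,F_A]\Big)+O(\epsilon(y)).
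\end{equation}

In case (i) we use the convexity bound $1/u\ge2/w-u/w^2$ with $u=\sqrt{\ell_D}\av{\zeta_y}$. On a good cell, $\ell_D^{-1/2}\ge1/u-C\eta K^{-1/2}$. In all cases $u\ge0$, and $E^T[u\,|\,F_A]\le Y(y)+C$ by Lemma \ref{lem-key}(b). So the conditional expectation in (\ref{step}) is at least $1/w-\Xi/w^2-C\epsilon$, evaluated at $y$. Therefore
\begin{equation}\label{super}
\bE\,\Xi(y')\le\Big(1+\frac{\Delta(y)}{4w(y)^2}\Big)\Xi(y)+C\epsilon(y).
\end{equation}
In case (ii) a good cell has $\ell_D\ge w(y)^2-3\eta K$, so (\ref{step}) gives at once
\begin{equation}\label{sub}
\bE\,\Xi(y')\ge\Xi(y)-C\epsilon(y).
\end{equation}

At the final site, $\Xi(x)=E^T[\sqrt{L(x)}\,|\,F_A]-\sqrt v+O(1)$. This is controlled by (\ref{bdry}) if $|x|<qR/4$. The contrary event has probability $O(K^{-10})$ by (\ref{beur}), and $|\Xi(x)|\le K^3$ always.

We now apply optional stopping. In case (i) we first multiply $\Xi(y_j)$ by $\prod_{i<j}(1+\Delta(y_i)/4w(y_i)^2)^{-1}$, which lies in $(0,1]$. Since the chain makes $O(K)$ steps on average, we obtain
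\begin{equation}\label{opt}
\mp\,\Xi(0)\le C\eta\sqrt K+C\,\bE\sum_jp(y_j),
\end{equation}
with the upper sign in case (i) and the lower sign in case (ii).

\v2\n{\it Step 5: conclusion.}
The cell $D(0)$ has centre $0$ and radius between $R/16$ and $R$, so there are at most five possibilities for it. For this cell, $Y(0)=E^T[\sqrt{\ell_{D(0)}}\,|\,F_A]+O(1)$. By Lemma \ref{lem-lln} with $\e=\eta^2$, and the Schwarz inequality on the exceptional event,
$$\sum_AP^T[F_A]\,|Y(0)-\sqrt t\,|\le\big(\eta\sqrt{t\vee K}+C\big)P^T[F_*]+e^{-K^{0.92}}.$$
On the other hand $w(0)^2=v+\pi^{-1}\log R+O(1)$. So for small $\eta$ the hypothesis on $t$ gives
$$\mp(\sqrt t-w(0))-\eta\sqrt{t\vee K}\ge c\de\sqrt K.$$
Multiply (\ref{opt}) by $P^T[F_A]$, sum over $A$, and use (\ref{sump}). The result is
$$\big(c\de\sqrt K-C\eta\sqrt K-CK^{0.3}\big)P^T[F_*]\le2e^{-K^{0.92}}.$$
For small $\eta$ and large $N$ the bracket exceeds $2$. So the crossing probability is at most $e^{-K^{0.92}}+e^{-K}\le e^{-K^{0.9}}$. How large $N$ must be does not depend on $R$, and the induction is complete. \qed

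\section{Proof of Theorem \ref{thm1}}

We return to the torus, and run the continuous-time walk until just before its $(n+1)$-th jump. Let $s_0$ and $s_1$ be powers of two with $N/2q^5<s_0\le N/q^5$ and $q^3\le s_1<2q^3$. Unless said otherwise, squares have as side a power of two $s\in[s_1,s_0]$. Put
$$\psi(s)=v+\pi^{-1}\log s.$$
A site is {\it remote} if it is at distance at least $N/q$ from the first and last positions of the walk. A square is remote if all its sites are.

Let $q\le R\le s_0$, and let $t(x,R)$ be $\frac2\pi\log q$ times the number of $(x,R)$-passages. A passage spends a mean time at least $1$ at $x$. So the mean number of passages begun by time $2n$ is $O(K)$ from any starting point, and by (\ref{bern}) their number exceeds $K^3$ with probability at most $e^{-K}$. Similarly $P[\max L>K^3]\le e^{-K}$.

If $x$ is remote, all its passages are complete. We apply Lemma \ref{lem-dec} to the first $T$ passages of the unstopped walk and sum over $T\le K^3$. This shows that Proposition \ref{prop1} and the estimate for $\bar L_Q$ in Lemma \ref{lem-lln} hold on the torus in the following sense: the probability that $x$ is remote and the conclusion fails with $t=t(x,R)$ is at most $CK^3e^{-K^{0.9}}$.

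Say that a set $W$ is {\it sparse} in a square $Q$ of side $s$ if every $s\times s/8$ or $s/8\times s$ rectangle in $Q$ is crossed lengthwise by a path avoiding $W$. By duality, this means that no such rectangle is crossed the short way by a $*$-path in $W$. The union of the lengthwise crossings is then connected; we call it the {\it net} of $Q$. If $W$ is sparse in $Q$ and in a subsquare of side $s/2$, the two nets meet. The same is true for $Q$ and its translate by $s/2$ along an axis.

\begin{prop}\label{prop2}
Fix $\de>0$. For each square $Q$ of side $s$, outside an event of probability at most $e^{-K^{0.7}}$, the following holds if $Q$ is remote.

{\rm(a)} If $\bar L_Q\le\psi(s)-3\de K$, then $W^+$ is sparse in $Q$.

{\rm(b)} If $\bar L_Q\ge\psi(s)+3\de K$, then $W^-$ is sparse in $Q$.

\n For $s=s_1$ the set in question does not meet $Q$ at all.
\end{prop}

\pf Put $R=s/40q$, and cover $Q$ by $O(q^2)$ discs $U(z,R)$ with $z\in Q$. A $*$-path that crosses one of the rectangles the short way also crosses one of the annuli $U(z,qR)\setminus U(z,R)$.

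Let $x$ be a central site of $Q$, and let $Q_z$ be a square of side $\lfloor R\rfloor$ containing $z$. Lemma \ref{lem-lln} compares $\bar L_Q$ with $t(x,s)$, this with $\bar L_{Q_z}$, and this with $t(z,R)$. So $|t(z,R)-\bar L_Q|\le\e(\bar L_Q\vee K)$, with $\e$ as small as we please. If $s=s_1$, the same lemma compares $\bar L_Q$ with $L(y)$ for every $y$ within distance $2b$ of $Q$.

Together with Proposition \ref{prop1}, this shows that outside an event of probability $e^{-K^{0.8}}$, assertion (a), the last assertion, and the following statement hold for a remote $Q$, with $2\de$ in place of $3\de$ in the first two:
\begin{equation}\label{W0}
\bar L_Q\ge\psi(s)+2\de K\ \Longrightarrow\ W^0\mbox{ is sparse in }Q.
\end{equation}
Call a remote square {\it exceptional} if one of these three statements fails for it.

It remains to prove (b). Consider the nested dyadic subsquares of $Q$, down to side $s_1$, that contain a uniformly chosen site of $Q$. Given the walk, the averages of $L$ over them form a martingale, and we may suppose it bounded by $K^3$. By optional stopping it stays above $\bar L_Q-1$ for a proportion at least $K^{-3}$ of the sites.

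The expected proportion of sites that lie in an exceptional subsquare is at most $CKe^{-K^{0.8}}$. So, outside an event of probability $\frac12e^{-K^{0.7}}$, this proportion is less than $K^{-3}$. There is then a nested sequence of subsquares, none exceptional, all with average at least $\bar L_Q-1$. By (\ref{W0}), $W^0$ is sparse in each of them, and their nets are joined together. The smallest one does not meet $W^-$.

A neighbour of a site outside $W^-$ belongs to $W^+$. So a path that avoids $W^0$ and starts outside $W^-$ never enters $W^-$. Hence the net of $Q$ avoids $W^-$. \qed

\v2
Let $Q(x,s)$ be a square of side $s$ with $x$ as a central site. For $0\le u\le1$ put $Z^x_u=\bar L_{Q(x,s)}/K$, where $s$ is the admissible side nearest to $N^{1-u}$.

\begin{prop}\label{prop3}
{\rm(a)} For $\e>0$ and every square $Q$ of side $s_0$, $P[|\bar L_Q-\th K|>\e K]\le e^{-K^{0.9}}$.

{\rm(b)} Let $x$, $x'$ and the starting point be at mutual distances at least $N/K$. Then $(Z^x,Z^{x'})$ converges in law, in the uniform norm, to two independent copies of $Z$. The convergence is uniform in $x$ and $x'$.
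\end{prop}

\pf (a) The transition probability of the torus at time $u$ differs from $N^{-2}$ by at most $Cu^{-1}e^{-cu/N^2}$. Hence a time interval of length $N^2K^{0.05}$ contributes to $\bar L_Q$ a mean of $K^{0.05}+O(\log q)$, from any starting point. Apply (\ref{bern}) with $\sigma=CK^{0.05}$. The running time is between $(1-\e')n$ and $(1+\e')n$ except with probability $e^{-c(\e')n}$, and $\bar L_Q$ increases with time. This gives (a).

(b) With probability tending to one, $x$ and $x'$ are remote. By Lemma \ref{lem-lln} we may replace $\bar L_{Q(x,s)}$ by $t(x,q^j)$, where $q^j\le s<q^{j+1}$.

Record the successive distinct circles of radii $q^{j+2}$ and $q^{j+3}$ about $x$ that the walk reaches, for these values of $j$. From a circle that is not an extreme one, the next move is inward with conditional probability $\frac12+O(1/q)$, by (\ref{green}). With probability tending to one there are at most $K^5$ moves. Since $K^5/q\to0$, the moves about $x$ and $x'$ can be coupled, with probability tending to one, to two independent sequences of fair coins.

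For fair coins and a fixed number of outermost passages, the numbers of passages, read inward, form a Galton--Watson process. Its offspring law is geometric, with mean $1$ and variance $2$. In one generation $u$ increases by $\Delta u=K^{-1}\log q$, and the increment of $t(x,q^j)/K$ has conditional variance $\frac4\pi\Delta u$ times its current value. By Feller's diffusion approximation \cite[Theorem 9.1.3]{EK}, the limit is $Z$.

The actual number of outermost passages is random. By (a) it lies, with probability tending to one, between the deterministic values corresponding to $\th\pm\e$. The difference of the two corresponding branching processes is, after scaling, a nonnegative martingale started near $2\e$. Letting $\e\downarrow0$ completes the proof. \qed

\v2\n{\it Proof of Theorem \ref{thm1}.}
Fix a small $\de>0$. We first pass from $L$ to $\nu$. Given the sequence of visited sites, the $L(y)$ are independent, and $L(y)$ is a sum of $\nu(y)$ standard exponential variables. Call $y$ {\it deviant} if $y\in V_+$ and $L(y)<(\la-\de)K$, or if $y\in V_-$ and $L(y)>(\la+\de)K$. This has conditional probability at most $N^{-c_1}$, for some $c_1=c_1(\la,\de)>0$.

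Take $b>3/c_1$. With probability tending to one there is no $*$-connected set of $b$ deviant sites. Then every $*$-path in $V_+$ with at least $b$ distinct sites lies in the set $W^+$ defined with level $(\la-\de)K$. Likewise every such path in $V_-$ lies in the set $W^-$ defined with level $(\la+\de)K$. By Proposition \ref{prop2}, apart from the exceptional events there, a remote square satisfies
\begin{equation}\label{final}
\pm\big(\bar L_Q-\psi(s)\big)\ge4\de K\ \Longrightarrow\ V_\mp\mbox{ is sparse in }Q.
\end{equation}
If moreover $s=s_1$ and $Q$ has no deviant site, then $Q\subset V_\pm$. With probability tending to one, for all but $o(N^2)$ sites $x$, all the squares $Q(x,s)$ are remote and have these properties, and $Q(x,s_1)$ has no deviant site. We discard the other sites.

Fix a sign. Let $\mathcal I$ be the set of $x$ such that $\pm(Z^x_u-\phi(u))\ge5\de$ for all $u$. Let $\mathcal O$ be the set of $x$ such that $\pm(Z^x_u-\phi(u))\le-5\de$ for some $u$. The line $\phi$ is positive, so almost surely $Z$ does not touch it without crossing it. By Proposition \ref{prop3}(b) and the second moment method, the densities of $\mathcal I$ and $\mathcal O$ converge in probability to $\rho_\pm$ and $1-\rho_\pm$ when $N\to\infty$ and then $\de\downarrow0$.

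If $x\in\mathcal O$, then by (\ref{final}) $V_\pm$ is sparse in some $Q(x,s)$. The net of this square surrounds $x$. So if $x\in V_\pm$, its cluster has at most $s_0^2=o(N^2)$ sites. This proves the theorem when $\rho_\pm=0$.

Now let $\rho_\pm>0$, so that $\pm(\th-\phi(0))>6\de$ for small $\de$. Consider the $O(q^{10})$ squares of side $s_0$ on a grid of mesh $s_0/2$, shortening the last mesh in each direction if necessary. By Proposition \ref{prop3}(a) and (\ref{final}), with probability tending to one $V_\mp$ is sparse in all the remote ones. The others lie in one or two boxes of side $O(N/q)$. Outside these boxes the nets belong to a single cluster $\mathcal G$ of $V_\pm$.

Any $*$-path of diameter at least $s_0/3$ that stays at distance $2s_0$ from these boxes crosses, the short way, a rectangle of one of the remaining squares. Therefore it meets $\mathcal G$. In particular no $*$-cluster of $V_\mp$ has diameter greater than $N/K$.

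Finally let $x\in\mathcal I$ be away from the boxes. By (\ref{final}), $V_\mp$ is sparse in every $Q(x,s)$, and $Q(x,s_1)\subset V_\pm$. The successive nets join $x$ in $V_\pm$ to the net of $Q(x,s_0)$, and hence to $\mathcal G$. Thus, up to $o(N^2)$ sites, $\mathcal G$ contains $\mathcal I$, and the sites of $\mathcal O$ lie in no cluster of more than $s_0^2$ sites. Letting $\de\downarrow0$, we conclude that $\sharp\mathcal G/N^2\to\rho_\pm$ and that every other cluster of $V_\pm$ has $o(N^2)$ sites. \qed

\end{document}
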